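\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thma}{{\bf Theorem A}}
\newtheorem*{thmb}{{\bf Theorem B}}
\newtheorem*{thmc}{{\bf Theorem C}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\la}{\lambda}
\newcommand{\e}{\mathbf e}
\newcommand{\M}{\mathsf M}
\newcommand{\St}{{\rm St}}
\newcommand{\Det}{{\rm Det}}
\newcommand{\sym}{S^{\bullet}(V)}
\newcommand{\wedg}{\wedge^{\bullet}(V)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Indecomposable summands of the symmetric algebra]
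{The decomposition of the symmetric algebra into indecomposable
$GL_n(q)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decompose the symmetric algebra $\sym$ of the natural
$GL_n(q)$-module $V$ into indecomposable modules, for all $n$ and $q$.
The summands are classified by explicit triples, and the graded
multiplicity of each one is given by a closed formula involving one
irreducible character of an algebraic group $GL_k$. We also determine
the socle of $\sym$, and show that the homomorphisms from any simple
module to $\sym$, or to $\sym\otimes\wedg$, form a free module over the
Dickson algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $q$ be a power of a prime $p$, and let $V=\F_q^n$ be the natural
module of $GL_n(q)$. By a theorem of Dickson \cite{D}, the invariants of
$GL_n(q)$ in $\sym$ form a polynomial algebra $D$ with generators of
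degrees $q^n-q^i$, $0\le i\le n-1$. Mui \cite{Mui} found the invariants
in $\sym\otimes\wedg$. His theorem was extended to parabolic subgroups
and determinant twists by Minh and T\`ung \cite{MT} and by Wan and Wang
\cite{WW1}; see also Crabb \cite{Cr}. The multiplicity of the Steinberg
module $\St$ was computed in \cite{MP, Mi, KM, WW1}.

As Wan and Wang point out, such results are partial answers to a larger
problem, which is to describe $\sym$ as a $GL_n(q)$-module. Other
partial answers are the composition multiplicities of simple modules
near $\St$ \cite{CW, WW2}, and the lowest degree in which a simple
$GL_n(p)$-module occurs as a submodule \cite{DW, MTr}.

The decomposition of $\sym$ into indecomposable summands was studied for
$n=2$ by Glover \cite{Gl} and by Alperin and Kov\'acs \cite{AK}. For
general $n$, Karagueuzian and Symonds \cite{KS}, who describe such a
decomposition as the ideal solution, proved that only finitely many
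isomorphism classes of summands occur. Symonds \cite{Sy1, Sy2} has since
related this finiteness, and the multiplicities, to homological algebra
and to the geometry of the action. To our knowledge, the list of the
summands, their number and their multiplicities have remained unknown.

\subsection{}
Our main goal is to determine all three. The simple $GL_n(q)$-modules
are the restrictions of the simple modules $L(\la)$ of the algebraic
group $GL_n$ with highest weights in
$$
\Lambda_n=\{\la\in\Z^n \mid 0\le \la_i-\la_{i+1}\le q-1\ \ (i<n),\quad
0\le\la_n\le q-2\}.
$$
For $\la\in\Lambda_n$, let $P(\la)$ be the projective cover of $L(\la)$
over $GL_n(q)$, and let $\ch_\la(z_1,\ldots,z_n)$ be the formal
character of $L(\la)$. Put
$$
a(\la)=n-1-\Big\lfloor \frac{\la_1}{q-1}\Big\rfloor\ \ge 0,
$$
and define
$$
H_\la(t)=\frac{\ch_\la(t,t^q,\ldots,t^{q^{n-1}})}
{\prod_{i=0}^{n-1}(1-t^{q^n-q^i})},
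\qquad
\Pi_\la(t)=t^{a(\la)(q^n-1)}H_\la(t).
$$
For $\mu\in\Lambda_k$ the same notation is used with $k$ in place of $n$.

\begin{thma}
The isomorphism classes of indecomposable summands of the
$GL_n(q)$-module $\sym$ are in bijection with the triples
\begin{equation}\label{eq:triples}
(k,j,\mu),\qquad 1\le k\le n,\quad 0\le j\le kq^{n-k}-n,\quad
\mu\in\Lambda_k .
\end{equation}
The summand $X(k,j,\mu)$ is absolutely indecomposable, and its graded
multiplicity as a direct summand of $\sym$ is
$$
t^{j}\,\Pi_\mu\big(t^{q^{n-k}}\big).
$$
In particular, the number of isomorphism classes is
$\binom{n+1}{2}(q^n-q^{n-1})-(n-1)(q^n-1)$.
\end{thma}

Theorem~\ref{thm:main} is a more precise version. It characterizes
$X(k,j,\mu)$ as the indecomposable summand which an explicit functor
$\Phi_{k,j}$ sends to the $GL_k(q)$-module $P(\mu)$. For $k=n$ we have
$X(n,0,\la)=P(\la)$. Restriction to subgroups gives a new proof of the
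finiteness theorem of \cite{KS}.

The characters $\ch_\mu$ are the only input in the formula. Some input
of this kind is unavoidable, since the growth of the multiplicity of
$P(\la)$ determines $\dim L(\la)$. We do not compute the composition
factors of the summands.

\subsection{}
The proof of Theorem~A starts from our second result, which extends the
theorem of Dickson and the formula of Kuhn and Mitchell \cite{KM} to all
simple modules.

\begin{thmb}
Let $\la\in\Lambda_n$.

(1) The $D$-module $\Hom_{GL_n(q)}(L(\la),\sym)$ is free of rank
$\dim L(\la)$. The graded multiplicity of $L(\la)$ in the socle of
$\sym$ is $H_\la(t)$.

(2) The graded multiplicity of $P(\la)$ as a direct summand of $\sym$ is
$\Pi_\la(t)$.
\end{thmb}

A basis is given in Theorem~\ref{thm:socle}. Wan and Wang had proposed a
formula for the socle multiplicities of a family of simple modules at
the end of \cite{WW2}. For $\la=0$, Part~(2) amounts to the computation
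of the image of the transfer by Shank and Wehlau \cite{SW}.

Freeness persists in the presence of the exterior algebra.

\begin{thmc}
For every $\la\in\Lambda_n$, the $D$-module
$\Hom_{GL_n(q)}(L(\la),\sym\otimes\wedg)$ is free of rank
$2^n\dim L(\la)$. If $\la_n\ge1$, its Hilbert series is
$$
H_\la(t)\prod_{i=0}^{n-1}\big(1+st^{-q^i}\big),
$$
where $s$ records the exterior degree.
\end{thmc}

When $L(\la)$ is a power of $\Det$, this is \cite[Theorems A and B]{WW1}
for the full group $GL_n(q)$. When $L(\la)$ is a nontrivial twist of
$\St$, it gives \cite[Theorem~C(2)]{WW1}.

\subsection{}
To deduce Theorem~A from Theorem~B, we filter the invariants of a group
of transvections by powers of a variable. The first $(n-1)(q-1)$ layers
are preserved by all equivariant endomorphisms of $\sym$, and each layer
is a symmetric algebra in $n-1$ variables. Iteration gives functors from
summands in $n$ variables to summands in $k$ variables. We show that
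these functors detect every summand, and we determine which of them
coincide.

Classifying summands by projective modules of smaller groups is the
method of the Brauer construction of Brou\'e and Puig \cite{Br, Th}.
Division by monic invariants, as a source of equivariant splittings, is
familiar from \cite{KS, Sy1}. Embeddings of simple modules by minors of
the Moore matrix appear in \cite{Mui, DW, MTr}. We use these ideas, but
our proofs do not depend on the results of those papers.

\subsection{}
Section~\ref{sec:prelim} collects notation and three lemmas. Theorem~B
is proved in Section~\ref{sec:socle}. The functors $\Phi_{k,j}$ are
constructed in Section~\ref{sec:reduction}, and they are used in
Section~\ref{sec:summands} to prove Theorem~A. Section~\ref{sec:ext}
contains the proof of Theorem~C.

\section{Dickson invariants, simple modules and transvections}
\label{sec:prelim}

All modules are over $\F_q$. We write $G=G_n=GL_n(q)$ and
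$S=S(n)=\sym=\F_q[x_1,\ldots,x_n]$, where $gx_j=\sum_i g_{ij}x_i$. The
component of degree $d$ is $S^d$. The group $G$ acts entrywise on
matrices over $S$ and over its field of fractions.

\subsection{The invariants of Dickson}
For $0\le m\le n$, let $W_m$ be the span of $x_1,\ldots,x_m$, and put
$$
F_m(x)=\prod_{w\in W_m}(x+w)=\sum_{i=0}^m(-1)^{m-i}Q_{m,i}\,x^{q^i}.
$$
This polynomial is $\F_q$-linear in $x$. Let $V_i=F_{i-1}(x_i)$, which
has degree $q^{i-1}$. The Moore matrix
$\M=(x_j^{q^{i-1}})_{1\le i,j\le n}$ satisfies
$$
g(\M)=\M g\qquad (g\in G).
$$
Its determinant $L_n=V_1\cdots V_n$ is a product of one nonzero vector
from each line of $V$. By \cite{D}, we have
$D=S^G=\F_q[Q_{n,0},\ldots,Q_{n,n-1}]$ and $Q_{n,0}=L_n^{q-1}$. We
abbreviate $Q_{n,0}$ to $Q$, and write $\ord$ for the $x_1$-adic
valuation.

\begin{lem}\label{lem:ord}
Let $\phi\in S[L_n^{-1}]$ be $G$-invariant. If $\ord\phi\ge e$, then
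$\phi\in Q^{\lceil e/(q-1)\rceil}D$.
\end{lem}

\begin{proof}
Suppose $\phi\neq0$, and write $\phi=Q^b\phi'$ with $b\in\Z$ and
$\phi'\in D\setminus QD$. If $x_1$ divided $\phi'$, then so would
$x_1^{q-1}$, by invariance under diagonal matrices. Since $G$ is
transitive on lines, $Q$ would then divide $\phi'$. Hence
$\ord\phi=b(q-1)$.
\end{proof}

\subsection{Simple and projective modules}
We use the following standard facts (see \cite{J, Hu}). For a dominant
weight $\la\in\Z^n$, the $GL_n$-module $L(\la)$ is defined over $\F_q$
and absolutely simple. It is a polynomial representation if
$\la_n\ge0$. Tensoring with $\Det$ adds $1$ to each $\la_i$, and
$L(\la)^*=L(-\la_n,\ldots,-\la_1)$. By Steinberg's theorem, the $L(\la)$
with $\la\in\Lambda_n$ form a complete list of pairwise non-isomorphic
simple $G$-modules, and they are absolutely simple over $G$.

Let $K\le\Gamma$ be finite groups, and let $\psi$ be a $K$-linear map
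between $\Gamma$-modules. Its transfer is
$\Tr_K^\Gamma(\psi)=\sum_{g\in\Gamma/K}g\psi g^{-1}$. We write
$\Tr^\Gamma$ when $K=1$, and we also write
$\Tr^\Gamma(v)=\sum_{g\in\Gamma}gv$ for a vector $v$. By Higman's
criterion, a $\Gamma$-linear map factors through a projective module if
and only if it equals $\Tr^\Gamma(\psi)$ for some linear map $\psi$. We
call such a map {\em $\Gamma$-projective}. For $R\le\Gamma$, Mackey's
formula reads
\begin{equation}\label{eq:Mackey}
\Tr_K^\Gamma(\psi)=\sum_{g\in R\backslash\Gamma/K}
\Tr^R_{R\cap gKg^{-1}}(g\psi g^{-1}).
\end{equation}
See \cite[\S3.6]{Be} for both statements.

\begin{lem}\label{lem:proj}
Let $X$ be a finite dimensional indecomposable $G$-module. The space of
$G$-projective maps $L(\la)\to X$ has dimension $1$ if $X\cong P(\la)$,
and is zero otherwise.
\end{lem}

\begin{proof}
Projective $G$-modules are injective, and $P(\la)$ is the injective hull
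of $L(\la)$. So a nonzero $G$-projective map $L(\la)\to X$ extends to a
map $P(\la)\to X$. This map is injective on the socle, hence injective,
hence split. Conversely, $\Hom_G(L(\la),P(\la))$ is one-dimensional and
consists of $G$-projective maps.
\end{proof}

\subsection{Groups of transvections}
Let $z,y_1,\ldots,y_r$ be part of a basis of $V$. Let $E\cong\F_q^r$ be
the group of substitutions $y_l\mapsto y_l+c_lz$ which fix the other
basis vectors. Let $C$ be the algebra generated by the
$y_l^q-z^{q-1}y_l$ and the basis vectors other than $z,y_1,\ldots,y_r$.

\begin{lem}\label{lem:RM}
We have $S^E=C[z]$ and $\Tr^E(S)=z^{r(q-1)}S^E$. Every $E$-linear
endomorphism of $S$ preserves $z^iS^E$ for $0\le i\le r(q-1)$.
\end{lem}

\begin{proof}
Let $M_d$ be the span of the monomials of degree $d$ in
$z,y_1,\ldots,y_r$ in which each $y_l$ has exponent at most $q-1$. It is
$E$-stable, and division with remainder gives
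$S=\bigoplus_d M_d\otimes C$. Setting $z=1$ embeds $M_d$ in the space of
functions on $\F_q^r$, where $E$ acts by translations. Hence
$M_d^E=\F_qz^d$. We have
\begin{equation}\label{eq:powersum}
\sum_{c\in\F_q}c^e=0\quad(0\le e<q-1),\qquad \sum_{c\in\F_q}c^{q-1}=-1,
\end{equation}
so $\Tr^E(M_d)\ne0$ exactly when $d\ge r(q-1)$. This proves the first
sentence.

Since $E$ is a $p$-group, every nonzero submodule of $M_d$ contains
$z^d$. If $d'<i\le d$ and $i\le r(q-1)$, then
$\dim M_{d'}<\dim M_i\le\dim M_d$. So every $E$-linear map
$M_d\to M_{d'}$ kills $z^d$. The last assertion follows.
\end{proof}

From now on, $N$ denotes the group $E$ for $z=x_1$ and
$(y_1,\ldots,y_r)=(x_2,\ldots,x_n)$. Thus
\begin{equation}\label{eq:TrN}
\Tr^N(S)=x_1^{(n-1)(q-1)}S^N .
\end{equation}

\section{The socle and the projective summands of $\sym$}
\label{sec:socle}

\subsection{An averaging identity}

\begin{lem}\label{lem:average}
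Let $\sigma$ be a matrix representation of $GL_n$ over $\F_q$ affording
$L(\nu)$, where $0\le\nu_i-\nu_{i+1}\le q-1$ for $i<n$ and
$1\le\nu_n\le q-1$. Then there is $u\in S$ such that
$$
\sum_{g\in G}g\big(u\,\sigma(\M)\big)=Q^n I,
$$
where $I$ is the identity matrix.
\end{lem}

\begin{proof}
Let $Z=(z_{ij})$ be a generic $n\times n$ matrix, and put
$T=\F_q[z_{ij}]/(z_{ij}^q)$. The ideal $(z_{ij}^q)$ is stable under
linear substitutions over any extension field. Hence the algebraic group
$GL_n\times GL_n$ acts on $T$ by left and right translations.

We claim that the entries of $\sigma(Z)$ are linearly independent in
$T$. They form a basis of a simple $GL_n\times GL_n$-module of
polynomials, so it suffices to find one element of this module which is
nonzero in $T$. The matrix coefficient of the highest weight vector is
$\prod_{i=1}^n\Delta_i^{\nu_i-\nu_{i+1}}$, where $\nu_{n+1}=0$ and
$\Delta_i$ is the upper left $i\times i$ minor of $Z$. Indeed, the two
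functions agree on the big Bruhat cell. Use the lexicographic order with
$z_{1n}>\cdots>z_{11}>z_{2n}>\cdots>z_{21}>\cdots$. The leading monomial
of $\Delta_i$ is then $\prod_{a+b=i+1}z_{ab}$, and these monomials
involve disjoint sets of variables. So all exponents in the leading
monomial of the product are at most $q-1$, and the claim follows.

The top component of $T$ has degree $n^2(q-1)$ and is spanned by
$\prod z_{ij}^{q-1}$. Let $f$ be a homogeneous polynomial of this
degree, with coefficients in an extension field. By \eqref{eq:powersum},
the sum of $f(g)$ over all $g\in M_n(\F_q)$ is $(-1)^{n^2}$ times the
coefficient of $\prod z_{ij}^{q-1}$ in $f$. Left translation acts on the
top component by a character of $GL_n$, which must be $\det^{n(q-1)}$ by
degree. Translating by $\M$, we obtain
\begin{equation}\label{eq:integral}
\sum_{g\in M_n(\F_q)}f(\M g)=Q^n\sum_{g\in M_n(\F_q)}f(g).
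\end{equation}

Multiplication into the top component is a perfect pairing on $T$. By
the claim, there is therefore a homogeneous polynomial $h$ such that the
entries of $h\sigma$ have degree $n^2(q-1)$ and
$\sum_{g\in M_n(\F_q)}h(g)\sigma(g)=I$. Apply \eqref{eq:integral} to
these entries. Singular matrices $g$ contribute nothing, because
$\nu_n\ge1$ implies that $\det Z$ divides $\sigma(Z)$. Hence $u=h(\M)$
has the required property.
\end{proof}

\subsection{A basis of covariants}\label{subsec:basis}
Let $\rho$ be the matrix representation of a rational $GL_n$-module $Y$
in a basis of weight vectors. We regard a linear map $\psi:Y\to S$ as a
row vector over $S$. The map $g\psi g^{-1}$ is then the row
$g(\psi)\rho(g)^{-1}$, and so
\begin{equation}\label{eq:untwist}
(g\psi g^{-1})\,\rho(\M)^{-1}=g\big(\psi\,\rho(\M)^{-1}\big).
\end{equation}
In particular, the $G$-linear maps $Y\to S$ are the rows
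$f=\phi\,\rho(\M)$ with entries in $S$, where $\phi$ is a row of
$G$-invariants in $S[L_n^{-1}]$. Multiplying all variables by $t$
replaces $\M$ by $\diag(t,t^q,\ldots,t^{q^{n-1}})\M$. Hence the row of
$\rho(\M)$ indexed by a vector of weight $\nu$ is homogeneous of degree
$\sum_i\nu_iq^{i-1}$.

\begin{thm}\label{thm:socle}
Let $\la\in\Lambda_n$, and let $\rho$ afford $L(\la)$.

(1) The rows of $\rho(\M)$ form a $D$-basis of $\Hom_G(L(\la),S)$.

(2) For $f\in\Hom_G(L(\la),S)$, the following are equivalent:
\begin{itemize}
\item[(a)] $f$ is $G$-projective;
\item[(b)] $f$ is $N$-projective;
\item[(c)] $f\in Q^{a(\la)}\Hom_G(L(\la),S)$.
\end{itemize}
\end{thm}

\begin{proof}
(1) The rows have entries in $S$, since $\rho$ is polynomial. They are
independent, since $\rho(\M)$ is invertible over $S[L_n^{-1}]$. Let
$f=\phi\,\rho(\M)$ belong to $\Hom_G(L(\la),S)$. We must show that
$\phi$ has entries in $D$. Lemma~\ref{lem:average} applies to
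$\sigma=\det\otimes\rho$. Multiplying its identity on the left by
$\phi$, we get
$$
Q^n\phi=\sum_{g\in G}g(uL_nf)=L_n\sum_{g\in G}\det(g)\,g(uf).
$$
The entries of the last sum lie in $\Tr^N(S)$. By \eqref{eq:TrN}, the
entries of $Q^n\phi$ have valuation at least $(n-1)(q-1)+1$. By
Lemma~\ref{lem:ord} they lie in $Q^nD$, as required.

(2) Clearly (a) implies (b). Suppose that
$f=\phi\,\rho(\M)=\Tr^N(\psi)$. The module $L(\la)^*\otimes\Det^{\la_1}$
is polynomial, so $L_n^{\la_1}\rho(\M)^{-1}$ has entries in $S$. By
\eqref{eq:untwist},
$$
L_n^{\la_1}\phi=\sum_{g\in N}g\big(\psi\,L_n^{\la_1}\rho(\M)^{-1}\big).
$$
By \eqref{eq:TrN}, the entries of $\phi$ have valuation at least
$(n-1)(q-1)-\la_1$. Lemma~\ref{lem:ord} now gives (c).

Finally, put $b=n-a(\la)$ and
$\sigma(Z)=\det(Z)^{b(q-1)}\cdot{}^t\rho(Z)^{-1}$. The last coordinate
of the highest weight of $\sigma$ is $b(q-1)-\la_1$, which lies between
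$1$ and $q-1$. So Lemma~\ref{lem:average} applies, and after
transposition it gives
$$
\sum_{g\in G}g\big(u\,\rho(\M)^{-1}\big)=Q^{a(\la)}I .
$$
By \eqref{eq:untwist}, the $i$th row of $Q^{a(\la)}\rho(\M)$ is the
transfer of the $i$th row of $uI$. The $G$-projective maps form a
$D$-submodule, so (c) implies (a) by Part~(1).
\end{proof}

\begin{proof}[Proof of Theorem~B]
Part~(1) follows from Theorem~\ref{thm:socle}(1) and the degrees of the
rows of $\rho(\M)$. By Lemma~\ref{lem:proj}, the multiplicity of
$P(\la)$ in $S^d$ is the dimension of the space of $G$-projective maps
$L(\la)\to S^d$. Since $Q$ has degree $q^n-1$, Part~(2) follows from
Theorem~\ref{thm:socle}(2).
\end{proof}

\begin{cor}\label{cor:Nfree}
An indecomposable $G$-summand $X$ of $S^d$ which is free over $N$ is
projective over $G$.
\end{cor}

\begin{proof}
The inclusion of a simple submodule in $X$ is $N$-projective. By
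Theorem~\ref{thm:socle}(2) it is $G$-projective as a map to $S$, and
hence as a map to the summand $X$. Now apply Lemma~\ref{lem:proj}.
\end{proof}

\begin{rem}
For $L(\la)=\St$ we have $a(\la)=0$ and
$\ch_\la=\prod_{i<j}(z_i^q-z_j^q)/(z_i-z_j)$. At $z_i=t^{q^{i-1}}$ this
product telescopes, and we recover the formula of \cite{KM}:
$$
H_\la(t)=\frac{t^{-n+\frac{q^n-1}{q-1}}}{\prod_{i=1}^n(1-t^{q^i-1})}.
$$
\end{rem}

\section{Reduction to general linear groups of smaller rank}
\label{sec:reduction}

In this section $0\le m\le n-1$ and $k=n-m$. Endomorphisms are not
required to preserve degrees.

\subsection{The homomorphisms $\beta_\e$}
Let
$$
K_m=\{g\in G\mid (g-1)V\subseteq W_m\},
$$
and let $R_m$ be the group of upper unitriangular matrices in $K_m$.
Thus $R_1=N$. We embed $G_k$ in $G$ as the lower right block. It
normalizes $R_m$, and the stabilizer of $W_m$ in $G$ is
$K_m\rtimes G_k$.

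Let $B_m$ be the algebra generated by $F_m(x_{m+1}),\ldots,F_m(x_n)$.
These generators are fixed by $K_m$, and $G_k$ acts on their span as on
its natural module. We therefore identify $B_m$ with $S(k)$, with
degrees multiplied by $q^m$. Let $A_m=\bigoplus_jA_m^j$ be the span of
the monomials in which each of $x_{m+1},\ldots,x_n$ has exponent less
than $q^m$. It is $K_m$-stable, and division with remainder gives an
isomorphism of $K_m$-modules
\begin{equation}\label{eq:AB}
S=A_m\otimes B_m .
\end{equation}
Let $p_j$ be the projection of $A_m$ onto its component $A_m^j$ of
degree $j$.

These constructions are transitive. Let $l\le m$, and use primes for the
objects attached to $B_l=S(n-l)$. Since $F_l$ is linear on $V$ with
kernel $W_l$, we have $F_m=F'_{m-l}\circ F_l$. Hence $V_{l+i}=V'_i$ and
$B_m=B'_{m-l}$. Also $R_m=R_l\rtimes R'_{m-l}$. Lemma~\ref{lem:RM} gives
$S^N=\F_q[V_1]\otimes B_1$, and so by induction
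\begin{equation}\label{eq:Rinv}
S^{R_m}=\F_q[V_1,\ldots,V_m]\otimes B_m .
\end{equation}

Call a sequence $\e=(e_1,\ldots,e_m)$ {\em admissible} if
$$
0\le e_i<(n-i)(q-1)\qquad(1\le i\le m).
$$
Its {\em weight} is $|\e|=\sum_ie_iq^{i-1}$, the degree of
$V^\e=V_1^{e_1}\cdots V_m^{e_m}$. For admissible $\e$ we define a map
$\beta_\e:\End_{R_m}(S)\to\End_{\F_q}(B_m)$, using \eqref{eq:Rinv}, by
$$
\beta_\e(\varphi)(b)=\text{the coefficient of }V^\e\text{ in }
\varphi(V^\e b).
$$
For $m=0$ this is the identity map.

\begin{lem}\label{lem:beta}
The map $\beta_\e$ is an algebra homomorphism which commutes with
conjugation by $G_k$. If $\e$ is the concatenation of $\e'$ and $\e''$,
where $\e'$ has length $l$, then
$\beta_\e=\beta'_{\e''}\circ\beta_{\e'}$ on $\End_{R_m}(S)$.
\end{lem}

\begin{proof}
The map commutes with conjugation because $G_k$ fixes $V_1,\ldots,V_m$.
Applied to $\e'$, this shows that $\beta_{\e'}(\varphi)$ is
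$R'_{m-l}$-linear when $\varphi$ is $R_m$-linear. The sequence $\e''$ is
admissible for $n-l$ variables, and the factorization follows from the
definition.

It remains to prove multiplicativity for $\e=(e)$. Since
$e+1\le(n-1)(q-1)$, Lemma~\ref{lem:RM} shows that every
$\varphi\in\End_N(S)$ preserves both $x_1^eS^N$ and $x_1^{e+1}S^N$. The
quotient of these spaces is $B_1$, and $\beta_\e(\varphi)$ is the
induced endomorphism.
\end{proof}

\subsection{The image of a transfer}

\begin{prop}\label{prop:transfer}
Let $\e$ be admissible of length $m$, let $j\ge0$, and let
$\theta\in\End_{\F_q}(B_m)$. Then
$$
\beta_\e\big(\Tr_{K_m}^G(p_j\otimes\theta)\big)=
\begin{cases}
\Tr^{G_k}(\theta),&\text{if } j=|\e|,\\
0,&\text{otherwise.}
\end{cases}
$$
\end{prop}

\begin{proof}
By \eqref{eq:AB}, the endomorphism $\psi=p_j\otimes\theta$ is
$K_m$-linear. Since $V^\e\in A_m$, we have $\beta_\e(\psi)=\theta$ if
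$j=|\e|$, and $\beta_\e(\psi)=0$ otherwise. Expand the transfer by
\eqref{eq:Mackey} with $R=R_m$. The double cosets which stabilize $W_m$
are the cosets $gK_m$ with $g\in G_k$. By Lemma~\ref{lem:beta}, they
contribute $\sum_{g\in G_k}g\beta_\e(\psi)g^{-1}$, which is the asserted
value.

Now suppose that $gW_m\ne W_m$, and put $J=R_m\cap gK_mg^{-1}$. It is
enough to show that $\beta_\e(\Tr_J^{R_m}\eta)=0$ for all
$\eta\in\End_J(S)$. Choose a hyperplane $U$ of $V$ which contains $gW_m$
but not $W_m$. Let $i\le m$ be minimal with $x_i\notin U$, and view $S$
as the polynomial ring in $x_i$ over $S^\bullet(U)$. For $h\in J$ we
have $(h-1)V\subseteq U$, so $J$ preserves the degree in $x_i$. The
polynomial $V_i$ is $R_m$-invariant, and it is monic in $x_i$ because
$x_1,\ldots,x_{i-1}\in U$.

Let $\delta:S\to S$ send a polynomial to its quotient on division by
$V_i$. By uniqueness of division with remainder, $\delta$ is $J$-linear.
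Writing $V_i$ also for multiplication by $V_i$, we have
$\delta\circ V_i=1$. Therefore
$$
\Tr_J^{R_m}(\eta)=\Tr_J^{R_m}(\eta\circ\delta)\circ V_i .
$$
By definition $\beta_\e(V_i)=0$. Since $\beta_\e$ is multiplicative, it
kills the right-hand side.
\end{proof}

\subsection{Sequences of equal weight}
We next show that $\beta_\e$ depends only on the length and the weight
of $\e$. The essential case is that of length two.

\begin{lem}\label{lem:move}
If $(e+q,f)$ and $(e,f+1)$ are both admissible, then
$\beta_{(e+q,f)}=\beta_{(e,f+1)}$.
\end{lem}

\begin{proof}
Put $j=e+q(f+1)$ and $\kappa=(n-2)(q-1)$. Admissibility gives
$e+2\le\kappa$ and $f+2\le\kappa$. Fix $\varphi\in\End_{R_2}(S)$, an
element $b\in B_2$, and a linear form $\xi$ on $B_2$. Define an
$R_2$-linear endomorphism of $A_2$ by
$$
\psi(a)=(p_j\otimes\xi)\big(\varphi(ab)\big).
$$
If $|\e|=j$, the coefficient of $V^\e$ in $\psi(V^\e)$ is
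$\xi(\beta_\e(\varphi)(b))$. So it suffices to show that
$V_1^{e+q}V_2^f$ and $V_1^eV_2^{f+1}$ are eigenvectors of $\psi$ with
the same eigenvalue.

Let $Y$ be the space of forms of degree $j$ in $x_1,x_2$. It consists of
the elements of $A_2^j$ which are invariant under all translations of
$x_3,\ldots,x_n$ by elements of $W_2$. Indeed, a polynomial of degree
less than $q^2$ in one variable which is invariant under $q^2$
translations is constant. Hence $\psi(Y)\subseteq Y$.

For $0\ne z\in W_2$, the substitutions $x_l\mapsto x_l+c_lz$ $(l\ge3)$
form a subgroup of $R_2$ which fixes $Y$. Apply Lemma~\ref{lem:RM} to
this subgroup and to the endomorphism $\psi\otimes1$ of $S$. It shows
that if $z^i$ divides $y\in Y$ and $i\le\kappa$, then $z^i$ divides
$\psi(y)$. Consequently, a product of $j$ nonzero elements of $W_2$ is
an eigenvector of $\psi$, provided that no line is represented more than
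$\kappa$ times.

Recall that
$V_2=\prod_{c\in\F_q}(x_2+cx_1)=x_2^q-x_1^{q-1}x_2$, and put
$h=x_1^eV_2^{f+1}/x_2$. By the bounds on $e$ and $f$, all three of
$hx_1$, $hx_2$ and $h(x_1+x_2)$ are eigenvectors. So $hx_1$ and
$hx_2=V_1^eV_2^{f+1}$ have the same eigenvalue. The substitutions
$x_2\mapsto x_2+cx_1$ lie in $R_2$, so they preserve the eigenspaces of
$\psi$. The sum of the images of $hx_1$ under these substitutions is
$$
x_1^{e+1}V_2^f\sum_{c\in\F_q}\frac{V_2}{x_2+cx_1}
=x_1^{e+1}V_2^f\,\frac{\partial V_2}{\partial x_2}
=-V_1^{e+q}V_2^f .
$$
Hence $V_1^{e+q}V_2^f$ lies in the same eigenspace.
\end{proof}

\begin{prop}\label{prop:weight}
The weights of the admissible sequences of length $m$ are the integers
$0,1,\ldots,kq^m-n$. If two such sequences $\e$ and $\mathbf f$ have the
same weight, then $\beta_\e=\beta_{\mathbf f}$.
\end{prop}

\begin{proof}
Put $c_i=(n-i)(q-1)-1$. The largest weight is
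$\sum_{i=1}^mc_iq^{i-1}=kq^m-n$. A {\em move} replaces two consecutive
entries $(e+q,f)$ of an admissible sequence by $(e,f+1)$, provided that
the result is admissible. Moves preserve the weight. They also preserve
$\beta_\e$, by the factorization in Lemma~\ref{lem:beta} and by
Lemma~\ref{lem:move} in the appropriate number of variables.

We claim that if the weight of $\e$ is not the largest one, then some
series of moves leads to a sequence with $e_1<c_1$. Let $i$ be minimal
with $e_i<c_i$. If $i>1$, then $e_{i-1}=c_{i-1}=c_i+q-1\ge q$. So a move
is possible in positions $i-1,i$, and it lowers $i$. This proves the
claim. Adding $1$ to the first entry then gives an admissible sequence
of the next weight, so all the stated weights occur.

We now show by induction on $m$ that sequences $\e=(e_1,\e')$ and
$\mathbf f=(f_1,\mathbf f')$ of equal weight are connected by moves and
their inverses. This is clear for $m\le1$. Assume that $e_1\ge f_1$. If
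$e_1>f_1$, then $e_1\ge f_1+q$ and $|\e'|<|\mathbf f'|$. By the claim
for $\e'$, we may suppose that $e_2<c_2$, and then a move lowers $e_1$
by $q$. Repeating this step, we reach $e_1=f_1$. The induction
hypothesis now applies to $\e'$ and $\mathbf f'$.
\end{proof}

\subsection{The functors $\Phi_{k,j}$}
By a {\em summand} of $S$ we mean a direct summand $X$ of some
$G$-module $S^d$. We choose a projection $\pi_X\in\End_G(S)$ onto $X$
which vanishes in the other degrees. Then
$\Hom_G(X,X')=\pi_{X'}\End_G(S)\pi_X$.

Let $0\le j\le kq^m-n$, and choose an admissible $\e$ of length $m$ and
weight $j$. By Lemma~\ref{lem:beta}, the rules
$$
\Phi_{k,j}(X)=\text{the image of }\beta_\e(\pi_X),\qquad
\Phi_{k,j}(\varphi)=\beta_\e(\varphi)
$$
define an additive functor from summands of the $G_n$-module $S(n)$ to
summands of the $G_k$-module $S(k)$. By Proposition~\ref{prop:weight},
it does not depend on $\e$. By Lemma~\ref{lem:beta}, a composite of such
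functors is again such a functor. The functor $\Phi_{n,0}$ is the
identity. Directly from the definition,
\begin{equation}\label{eq:PhiS}
\Phi_{k,j}(S^d)=S(k)^{(d-j)/q^m},
\end{equation}
where the right-hand side is zero unless $(d-j)/q^m$ is a nonnegative
integer.

\section{The indecomposable summands of $\sym$}\label{sec:summands}

The following theorem contains Theorem~A. The count given there follows
from $|\Lambda_k|=q^k-q^{k-1}$.

\begin{thm}\label{thm:main}
Let $(k,j,\mu)$ run over the triples \eqref{eq:triples}, and put
$m=n-k$.

(1) Up to isomorphism, there is a unique indecomposable summand
$X=X(k,j,\mu)$ of $S$ such that $P(\mu)$ is a direct summand of
$\Phi_{k,j}(X)$. It satisfies $\Phi_{k,j}(X)\cong P(\mu)$.

(2) The graded multiplicity of $X(k,j,\mu)$ in $S$ is
$t^j\,\Pi_\mu(t^{q^m})$.

(3) The module $X(k,j,\mu)$ is absolutely indecomposable, and it is a
direct summand of $\Ind_{K_m}^GA_m^j$.

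(4) Every indecomposable summand of $S$ is isomorphic to $X(k,j,\mu)$
for exactly one triple.
\end{thm}

\begin{proof}
Write $\Phi=\Phi_{k,j}$. Let $X$ and $X'$ be summands of $S$, and let
$\alpha:\Phi(X)\to\Phi(X')$ be a $G_k$-projective map. Composing with
the projection onto $\Phi(X)$, we view $\alpha$ as an endomorphism of
$B_m$, and we write $\alpha=\Tr^{G_k}(\theta)$. By
Proposition~\ref{prop:transfer}, the map
$$
\tilde\alpha=\pi_{X'}\circ\Tr_{K_m}^G(p_j\otimes\theta)\circ\pi_X
\ \in\Hom_G(X,X')
$$
satisfies
\begin{equation}\label{eq:lift}
\Phi(\tilde\alpha)=\alpha,\qquad
\Phi_{k,j'}(\tilde\alpha)=0\quad(j'\ne j).
\end{equation}
We shall combine this with Fitting's lemma: an endomorphism of a finite
dimensional indecomposable module is either nilpotent or invertible.

(1) By Theorem~B(2) for $G_k$, the module $P(\mu)$ is a summand of
$S(k)$. By \eqref{eq:PhiS} and the Krull--Schmidt theorem, it is a
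summand of $\Phi(X)$ for some indecomposable summand $X$ of $S$. For any
such $X$, let $\alpha$ be a projection of $\Phi(X)$ onto $P(\mu)$. Then
$\tilde\alpha$ is not nilpotent, so it is invertible. Hence $\alpha$ is
invertible, and $\Phi(X)\cong P(\mu)$.

Let $X'$ be another such summand, and choose mutually inverse
isomorphisms $\alpha:\Phi(X)\to\Phi(X')$ and $\gamma$. Neither
$\tilde\gamma\tilde\alpha$ nor $\tilde\alpha\tilde\gamma$ is nilpotent.
So both are invertible, and $X\cong X'$.

(2) Decompose $S^d$ into indecomposable modules and apply $\Phi$. By
(1), the multiplicity of $X(k,j,\mu)$ in $S^d$ equals that of $P(\mu)$
in $\Phi(S^d)$. Now use \eqref{eq:PhiS} and Theorem~B(2) for $G_k$.

(3) Let $X=X(k,j,\mu)$. The algebra homomorphisms
$$
\End_G(X)\longrightarrow\End_{G_k}(P(\mu))\longrightarrow
\End_{G_k}(L(\mu))=\F_q
$$
show that the local algebra $\End_G(X)$ has residue field $\F_q$. So $X$
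is absolutely indecomposable.

Take $\alpha$ to be the identity of $\Phi(X)$. The automorphism
$\tilde\alpha$ of $X$ is the transfer of a $K_m$-linear map which
factors through $A_m^j\otimes B_m$. Hence $\tilde\alpha$ factors through
$\Ind_{K_m}^G(A_m^j\otimes B_m)$, a direct sum of copies of
$\Ind_{K_m}^GA_m^j$. Therefore $X$ is a summand of one of these copies.

(4) We first show that $X=X(k,j,\mu)$ determines its triple. The integer
$k$ is the order of the pole at $t=1$ of the series in (2). By
\eqref{eq:lift}, the automorphism $\tilde\alpha$ used in (3) is killed
by $\Phi_{k,j'}$ for all $j'\ne j$. So $j$ is the only index with
$\Phi_{k,j}(X)\ne0$. Finally, $\Phi_{k,j}(X)$ determines $\mu$.

Now let $X$ be any indecomposable summand. By (1), it remains to show
that some $\Phi_{k,j}(X)$ has a nonzero projective summand. We use
induction on $n$. If $X$ is projective, as is always the case for $n=1$,
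we take $k=n$.

Suppose that $X$ is not projective. We claim that
$\Phi_{n-1,e}(X)\ne0$ for some $e$ with $0\le e<(n-1)(q-1)$. Otherwise
$\pi_X$ maps $x_1^eS^N$ into $x_1^{e+1}S^N$ for all these $e$. As
$\pi_X$ is idempotent, \eqref{eq:TrN} gives
$$
X^N=\pi_X(S^N)\subseteq x_1^{(n-1)(q-1)}S^N=\Tr^N(S).
$$
Applying $\pi_X$, we obtain $X^N=\Tr^N(X)$. Write $X$, as an $N$-module,
as the sum of a free module and a module $X_0$ without free summands.
Since $N$ is a $p$-group, $\Tr^N(X_0)=0$. So $X_0^N=0$, and hence
$X_0=0$. This contradicts Corollary~\ref{cor:Nfree}, and the claim
follows.

By induction, some functor $\Phi_{k,j'}$ for $n-1$ variables sends the
nonzero summand $\Phi_{n-1,e}(X)$ of $S(n-1)$ to a module with a nonzero
projective summand. The composite of the two functors is
$\Phi_{k,e+qj'}$. This completes the proof.
\end{proof}

\begin{rem}
For $GL_3(2)$ there are ten summands. Put $\delta_1=1-t^4$,
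$\delta_2=\delta_1(1-t^6)$ and $\delta_3=\delta_2(1-t^7)$. Theorem~A
gives the following multiplicities.
$$
\begin{array}{c|c|c|c|c}
k&j&\mu&\text{multiplicity}&\text{dimension}\\ \hline
1&0,\ 1&(0)&t^j/\delta_1&1,\ 3\\
2&0,\ 1&(1,0)&t^j(t^2+t^4)/\delta_2&6,\ 10\\
2&0,\ 1&(0,0)&t^{j+6}/\delta_2&14,\ 10\\
3&0&(2,1,0)&t^4(1+t)(1+t^2)(1+t^3)/\delta_3&8\\
3&0&(1,0,0)&(t^8+t^9+t^{11})/\delta_3&16\\
3&0&(1,1,0)&(t^{10}+t^{12}+t^{13})/\delta_3&16\\
3&0&(0,0,0)&t^{14}/\delta_3&8
\end{array}
$$
The dimensions of the four projective modules are classical. The other
six are read off from $\dim S^d$ for $d\le7$. As a check, the sum of the
multiplicities weighted by these dimensions is $(1-t)^{-3}$.
\end{rem}

\section{The covariants in $\sym\otimes\wedg$}\label{sec:ext}

\begin{proof}[Proof of Theorem~C]
Fix $0\le i\le n$. Let $\rho$ and $\tau$ afford $L(\la)$ and
$\wedge^i(V)^*$, respectively. Put $\varrho=\rho\otimes\tau$, and let
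$r$ be its dimension. Both $\tau(Z)^{-1}$ and $\det(Z)\tau(Z)$ have
polynomial entries. By \S\ref{subsec:basis}, the elements of
$$
\Hom_G\big(L(\la),S\otimes\wedge^i(V)\big)
=\Hom_G\big(L(\la)\otimes\wedge^i(V)^*,S\big)
$$
are the rows $\phi\,\varrho(\M)$ with entries in $S$ and with $\phi$
invariant. For such a row, multiplication by $1\otimes\tau(\M)^{-1}$
shows that $\phi\,(\rho(\M)\otimes1)$ has entries in $S$. So
$\phi\in D^r$ by Theorem~\ref{thm:socle}(1). The module in question is
therefore
$$
\mathcal C=\{\phi\in D^r\mid \phi\,\varrho(\M)\text{ has entries in }S\}.
$$

If $\la_n\ge1$, then $\varrho$ is polynomial and $\mathcal C=D^r$. The
degrees of the rows of $\varrho(\M)$, summed over $i$, give the stated
Hilbert series.

Suppose that $\la_n=0$. The representation
$\varrho^+=\det\otimes\varrho$ is polynomial, so it extends
multiplicatively to all matrices. In particular
$QD^r\subseteq\mathcal C$, and $\mathcal C$ has rank $r$. A row
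$\phi\in D^r$ lies in $\mathcal C$ if and only if $L_n$ divides the
entries of $\phi\,\varrho^+(\M)$. These entries span a $G$-stable space,
so this happens if and only if they vanish at $x_n=0$.

Put $y_l=(-1)^{n-1-l}Q_{n-1,l-1}$ for $1\le l\le n-1$. At $x_n=0$ we
have $F_n=F_{n-1}^q$. Hence setting $x_n=0$ identifies $\bar D=D/QD$
with $\F_q[y_1^q,\ldots,y_{n-1}^q]$. Let $u(y)$ be the identity matrix
with its last row replaced by $(y_1,\ldots,y_{n-1},1)$. Since $F_{n-1}$
vanishes on $W_{n-1}$, we have
$$
\M|_{x_n=0}=u(y)\,\diag(1,\ldots,1,0)\,\diag(\M',1),
$$
where $\M'$ is the Moore matrix in $n-1$ variables. The last factor is
invertible over the field of fractions. Put
$\varepsilon=\varrho^+(\diag(1,\ldots,1,0))$. Then $D^r/\mathcal C$ is
isomorphic to the image of
$$
\Psi:\bar D^r\longrightarrow\F_q[y_1,\ldots,y_{n-1}]^r,\qquad
\phi\longmapsto\phi\,\varrho^+(u(y))\,\varepsilon .
$$

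This is a map between free $\bar D$-modules of finite rank. For
$c\in\overline{\F}_q^{\,n-1}$, its fiber at the point $y_l^q=c_l^q$ is
$$
\phi\longmapsto\phi\,\varrho^+(u(c))\,\varrho^+(u(y-c))\,\varepsilon
\quad \bmod\ \big((y_1-c_1)^q,\ldots,(y_{n-1}-c_{n-1})^q\big).
$$
As $\varrho^+(u(c))$ is invertible, the rank of this fiber does not
depend on $c$. So the cokernel of $\Psi$ is projective over $\bar D$,
and hence so is its image. Thus $D^r/\mathcal C$ has projective
dimension at most $1$ over $D$. The graded $D$-module $\mathcal C$ is
therefore projective, and hence free. Summing the ranks over $i$ gives
$2^n\dim L(\la)$.
\end{proof}

\end{document}
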